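\documentclass{amsart}
\usepackage[english]{babel}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\cat}{\mathrm{cat}}
\newcommand{\g}{\mathsf{g}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\Tor}{\mathrm{Tor}}
\newcommand{\MU}{\mathrm{MU}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\KK}{\mathcal{K}}

\title{Growth of the Schwarz genus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We determine asymptotically the largest Schwarz genus of a finite covering with prescribed monodromy
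over an $n$-dimensional base. If the monodromy group $G$ acts on the fibre $F$, then this genus is
$n/c+o(n)$, where $c$ is the minimum of an explicit integer $c(A)$ over the abelian subgroups $A\le G$
of prime power order that have no fixed point in $F$. The proof rests on a theorem about arbitrary
fibrations: the genus grows along the skeleta of the base at a well-defined rate, and this rate is
computed by complex cobordism. It follows that the rate is preserved by fibrewise maps that split in
complex cobordism, with no assumption on their connectivity. We also show that the rate of a fibre
product is the maximum of the rates of its factors, compute the rate for all sphere bundles with
finite linear structure group, and give applications to category and topological complexity.
\end{abstract}
\maketitle

%======================================================================
\section{Introduction}
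%======================================================================

The \emph{Schwarz genus} $\g(\xi)$ of a fibration $\xi\colon E\to B$ is the least number of open sets
that cover $B$ and over each of which $\xi$ has a section. Thus a fibration with a global section has
genus 1, and we normalize the Lusternik--Schnirelmann category in the same way. The basic properties
of these invariants can be found in \cite{Schwarz} and \cite{CLOT}.

Our aim is to describe how the genus depends on the dimension of the base. Write $\g_n(\xi)$ for the
genus of the restriction of $\xi$ to the skeleton $B^{(n)}$. F\'elix, Halperin and Thomas \cite{FHT}
showed that the category of a non-contractible complex bounds the categories of its skeleta.
Pave\v si\'c \cite{Pav} explained this by a comparison theorem, according to which a fibrewise map
preserves the genus if it is sufficiently highly connected on the fibres, and deduced monotonicity
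results for topological complexity. These results do not say how fast the invariants grow.

The question is already difficult for finite coverings. Let a finite group $G$ act on a finite set
$F$, and let $\g_n(G,F)$ stand for $\g_n(EG\times_GF\to BG)$. This is the largest genus of a covering
with structure group $G$ and fibre $F$ over an $n$-dimensional complex. In the language of Smale and
Vassiliev, it is the number of continuous rules needed, in the worst case, to select one solution of
a problem that has $n$ real parameters and monodromy $(G,F)$. Classically $\g_n(G,F)=n+1$ for
non-trivial regular coverings. By a theorem of Assadi and of Clapp and Puppe
\cite[Theorem 6.4]{CP}, the same holds when $G$ is elementary abelian and has no fixed point. For
cyclic $p$-groups the growth can be slower, and its rate follows from the work of Stolz \cite{Stolz},
Bartsch \cite{Bartsch1}, Meyer \cite{Meyer} and Crabb \cite{Crabb}, where the lower bounds come from
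$K$-theory. For a general $p$-group without fixed points Bartsch \cite{Bartsch2} proved that the genus
is unbounded. Some important individual coverings have also been computed, most recently the braid
covering \cite{CS}.

We determine the rate of growth for all $G$ and $F$. For an abelian $p$-group $A$ of exponent $p^l>1$
let $A[p^i]$ be the subgroup of elements killed by $p^i$, and put
\begin{equation}\label{eq:c}
c(A)=1+\Big(1-\frac1{|A[p]|}\Big)\sum_{i=1}^{l-1}|A[p^i]|.
\end{equation}
Let $c(G,F)$ be the minimum of the integers $c(A)$ over the abelian subgroups $A\le G$ of prime power
order with $F^A=\emptyset$, and let $c(G,F)=\infty$ if there are none. Our main result,
Theorem \ref{thm:coverings}, states that
$$\frac{n+1}{c(G,F)}\ \le\ \g_n(G,F)\ \le\ \frac{n}{c(G,F)}+o(n).$$
We have $c((\ZZ/p)^r)=1$ and $c(\ZZ/p^l)=p^{l-1}$, in agreement with the known cases, but for instance
$c(\ZZ/8\times\ZZ/2)=10$. Such values are invisible to $K$-theory: the obstruction that we attach to a
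subgroup of rank $r$ lives in Morava $E$-theory of height $r$. We do not obtain an explicit bound for
the error term.

Section 2 treats arbitrary fibrations. Theorem \ref{thm:growth} shows that $\g_n(\xi)/n$ converges and
that the limit can be computed in complex cobordism. For the category the existence of the limit also
follows from the superadditivity of the categorical sequences of Nendorf, Scoville and Strom
\cite{NSS}. The main input is the Hopkins--Smith form of the nilpotence theorem \cite{DHS}. As a
consequence we obtain an asymptotic counterpart of Pave\v si\'c's comparison theorem that needs no
connectivity hypothesis. The three parts of Section 3 deal with coverings, with other bundles with
finite structure group, and with category and topological complexity. The reduction to abelian
subgroups follows the method of \cite{HKR} and \cite{MNN}, and the numbers \eqref{eq:c} arise from
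Drinfeld's level structures \cite{Drinfeld,Strickland}.

All spaces have the homotopy type of CW-complexes, $B$ is a connected CW-complex, and all fibres are
non-empty. A spectrum is $n$-connective if its homotopy groups vanish below degree $n$.

%======================================================================
\section{Comparison of growth rates}
%======================================================================

Let $\xi\colon E\to B$ be a fibration with fibre $F$. We write $F^{*k}$ both for the $k$-fold join and
for the $k$-fold fibrewise join of $\xi$. By Schwarz's theorem \cite[Theorem 3]{Schwarz},
$\g(\xi)\le k$ if and only if $F^{*k}$ has a section. By cellular approximation, $\g_n(\xi)$ bounds
the genus of every pullback of $\xi$ to a complex of dimension at most $n$. A fibrewise map from $\xi$
to $\xi'$ gives $\g_n(\xi)\ge\g_n(\xi')$.

We will work with local systems of spectra on $B$, that is, with the $\infty$-category of functors from
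$B$ to spectra. Smash products and connectivity are understood fibrewise, and an ordinary spectrum is
viewed as a constant system. Let $\Lambda$ be the sphere spectrum $\Sph$ or the complex cobordism
spectrum $\MU$. A \emph{$\Lambda$-class} is a map $f\colon\Lambda\to X$ of local systems of
$\Lambda$-modules. Classes are multiplied by taking smash products over $\Lambda$. An $\Sph$-class $f$
determines an $\MU$-class $f_\MU=\MU\wedge f$. The \emph{order} of a class is
$$\ord(f)=\sup\{n\ge0\mid f\text{ is null-homotopic over }B^{(n-1)}\}.$$

The basic example is the \emph{Euler class} of $\xi$, defined by the cofibre sequence
$$\Sigma^\infty F_+\longrightarrow\Sph\xrightarrow{\ e_\xi\ }T_\xi.$$
The fibre of $T_\xi$ is the suspension spectrum of the unreduced suspension $SF$. The Euler class
vanishes wherever $\xi$ has a section, and the Euler class of $F^{*k}$ is $e_\xi^k$.

\begin{lemma}\label{lem:order}
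A class has order at least $n$ if and only if it factors through an $n$-connective local system.
Consequently $\ord(ff')\ge\ord(f)+\ord(f')$.
\end{lemma}
\begin{proof}
The case $n=0$ is trivial. Sections of an $n$-connective system vanish over $B^{(n-1)}$ by obstruction
theory. Conversely, let $\beta$ be the fibration that replaces the inclusion $B^{(n-1)}\to B$. A class
that vanishes over $B^{(n-1)}$ factors through $\Lambda\wedge T_\beta$, which is $n$-connective because
the fibre of $\beta$ is $(n-2)$-connected.
\end{proof}

By superadditivity, the \emph{asymptotic order}
$$\rho(f)=\lim_{k\to\infty}\frac{\ord(f^k)}k=\sup_k\frac{\ord(f^k)}k\in[0,\infty]$$
exists, and $\rho(f^k)=k\rho(f)$. The next lemma will allow us to compute it after a change of
coefficients.

\begin{lemma}\label{lem:descent}
Let $R$ be an associative algebra in local systems of $\Lambda$-modules, and assume that the fibre $J$
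of the unit $\Lambda\to R$ is $(-1)$-connective. Let $f\colon\Lambda\to X$ be a class with $X$
connective, whose image in $R\wedge X$ has order at least $n\ge 0$. Then for all $M,s\ge1$ the image of
$f^M$ in $(\Lambda/J^{\wedge s})\wedge X^{\wedge M}$ has order at least $nM-(n+1)s$.
\end{lemma}
\begin{proof}
The image of $f$ in $R\wedge X$ factors through an $n$-connective system $N$. Hence $f$ lifts to the
homotopy pullback $Q$ of $X\to R\wedge X\leftarrow N$, and there is a cofibre sequence
$J\wedge X\to Q\to N$. Give both $Q$ and $X$ the two-step filtration with $\Fil^1=J\wedge X$, and give
their smash powers the product filtrations. The quotient $Q^{\wedge M}/\Fil^s$ is an iterated
extension of the systems $(J\wedge X)^{\wedge i}\wedge N^{\wedge(M-i)}$ with $i<s$, so it is
$(nM-(n+1)s)$-connective. Therefore the image of $f^M$ in $X^{\wedge M}/\Fil^s$ has at least the stated
order.

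It remains to show that $\Fil^sX^{\wedge M}\to X^{\wedge M}$ factors through
$J^{\wedge s}\wedge X^{\wedge M}$. The multiplication of $R$ shows that $R\wedge J\to R$ is null. Thus
the filtered object $R\wedge X$ is equivalent to $R\wedge\mathrm{gr}X$, where $\mathrm{gr}X$ denotes
the filtered object with the same terms as $X$ and with zero transition map. Applying this to one
factor at a time, we see that each map $\Fil^{i+1}X^{\wedge M}\to\Fil^iX^{\wedge M}$ with $i\ge0$
becomes null after smashing with $R$. Indeed, $\mathrm{gr}X$ is the sum of $X$, with its trivial
filtration in degree 0, and of an object all of whose transition maps vanish, and this property is
inherited by smash powers. Each transition map therefore lifts to $J\wedge\Fil^iX^{\wedge M}$, and
composing $s$ such lifts gives the factorization.
\end{proof}

We use the following form of the nilpotence theorem. A proof is given in \cite{Mathew}; see also
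\cite[Appendix B]{BHS}.

\begin{theorem}[Hopkins--Smith]\label{thm:HS}
For every prime $p$ there is a function $s_p(L)=o(L)$ with the following property. If $Y$ is a
connective $p$-local spectrum and $i\le L$, then every element of $\pi_iY$ of Adams--Novikov filtration
at least $s_p(L)$ is zero.
\end{theorem}

\begin{proposition}\label{prop:MU}
If $f\colon\Sph\to X$ is a class with $X$ connective, then $\rho(f)=\rho(f_\MU)$.
\end{proposition}
\begin{proof}
The fibre of $\Sph_{(p)}\to\mathrm{BP}$ is $(2p-3)$-connective, so we may assume that
$s_p(L)\le L/(2p-3)+1$. Hence $s(L)=\max_ps_p(L)$ is also $o(L)$. Let $J$ be the fibre of
$\Sph\to\MU$, and let $P$ be a finite $L$-skeleton of $J^{\wedge s(L)}$. Theorem \ref{thm:HS}, applied
to the $L$-fold suspension of the dual of $P$, shows that $P\to\Sph$ is null at every prime, and hence
null. It follows that the Postnikov section $\Sph\to\tau_{\le L}\Sph$ factors through
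$\Sph/J^{\wedge s(L)}$.

Suppose that $\ord(f_\MU)\ge n$, and take $L=nM$. By Lemma \ref{lem:descent}, over the skeleta of
dimension less than $nM-(n+1)s(L)$ the class $f^M$ lifts to $\tau_{>L}\Sph\wedge X^{\wedge M}$, so it
vanishes there. Letting $M\to\infty$ we obtain $\rho(f)\ge n$. Applied to the powers of $f$ this gives
$\rho(f)\ge\rho(f_\MU)$. The opposite inequality is clear.
\end{proof}

We next pass from stable classes to actual sections. The dimensions involved are in general outside the
stable range, but the passage costs only a bounded number of open sets. We regard $F^{*l}$ as the
subspace of $F^{*(l+1)}$ spanned by the first $l$ factors.

\begin{lemma}\label{lem:sections}
Assume that $\ord(e_\xi^k)\ge n\ge1$. Then there is an integer $C$ with the following property. For
every simplicial complex $K$ over $B$ there are sections of $F^{*(C+jk)}$ over $K^{(jn-1)}$,
$j=1,2,\ldots$, each of which extends the previous one.
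\end{lemma}
\begin{proof}
For a pointed space $W$ and any space $X$ there is a natural equivalence $W*X\simeq W\wedge SX$, under
which the inclusion of $W$ corresponds to $W\wedge(S^0\to SX)$. If $X$ is also pointed, then
$SX\simeq\Sigma X$. We apply these facts fibrewise over $B^{(n-1)}$.

By the Freudenthal theorem there is a $q$ such that the $q$-fold fibrewise suspension of
$S^0\to S(F^{*k})$ is null over $B^{(n-1)}$. The join $F^{*n}$ has $(n-2)$-connected fibre, so it has a
section over $B^{(n-1)}$. Hence for $l\ge C:=n(q+1)$ the restriction of $F^{*l}$ to $B^{(n-1)}$ is a
$q$-fold fibrewise suspension. It follows that over $B^{(n-1)}$ the inclusion
\begin{equation}\label{eq:inclusion}
F^{*l}\longrightarrow F^{*(l+k)}\qquad(l\ge C)
\end{equation}
is fibrewise homotopic to a map that is constant on each fibre. The same is then true over every space
that maps to $B$ and has the homotopy type of a complex of dimension less than $n$.

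Suppose that a section $\sigma$ of $F^{*l}$, $l=C+jk$, is given over $K^{(jn-1)}$; for $j=0$ this
skeleton is empty. Put $L=K^{(jn+n-1)}$ and extend $\sigma$ to an open neighbourhood $U$ of
$K^{(jn-1)}$ in $L$. The complement $V=L-K^{(jn-1)}$ deformation retracts onto a subcomplex of the
barycentric subdivision of dimension less than $n$. So over $V$ there is a fibrewise homotopy $H_t$
from \eqref{eq:inclusion} to a map $H_1$ that is constant on fibres. Choose $\varphi\colon L\to[0,1]$
equal to $0$ near $K^{(jn-1)}$ and to $1$ near $L-U$. The section $x\mapsto H_{\varphi(x)}(\sigma(x))$
over $U\cap V$ extends by $\sigma$ over $K^{(jn-1)}$ and by $H_1$ over $L-U$. This is the required
section over $L$.
\end{proof}

We can now prove the main result of this section.

\begin{theorem}\label{thm:growth}
For every fibration $\xi$ the \emph{growth rate} $\gamma(\xi)=\lim_{n\to\infty}\g_n(\xi)/n$ exists, and
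$$\gamma(\xi)=\frac1{\rho\big((e_\xi)_\MU\big)}.$$
Moreover, $\g_n(\xi)\ge(n+1)\gamma(\xi)$ for every $n$.
\end{theorem}
\begin{proof}
Put $\rho=\rho(e_\xi)$. Since $T_\xi$ is 1-connective, $\rho\ge1$. If $\g_n(\xi)=k$, then
$\ord(e_\xi^k)\ge n+1$, so $\g_n(\xi)\ge(n+1)/\rho$. Conversely, suppose that $\ord(e_\xi^k)\ge n\ge1$.
Lemma \ref{lem:sections}, applied to a $d$-dimensional simplicial complex equivalent to $B^{(d)}$, gives
$\g_d(\xi)\le C+k\lceil(d+1)/n\rceil$. Hence $\limsup_d\g_d(\xi)/d\le k/n$, and $k/n$ can be taken
arbitrarily close to $1/\rho$. Thus $\gamma(\xi)=1/\rho$, and Proposition \ref{prop:MU} completes the
proof.
\end{proof}

\begin{corollary}\label{cor:comparison}
Let $\xi$ and $\xi'$ be fibrations over $B$ with fibres $F$ and $F'$. If there is a map
$\MU\wedge F_+\to\MU\wedge F'_+$ of local systems of $\MU$-modules that commutes with the augmentations
to $\MU$, then $\gamma(\xi)\ge\gamma(\xi')$. In particular $\gamma(\xi)=\gamma(\xi')$ if some fibrewise
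map from $\xi$ to $\xi'$ induces a split epimorphism of these systems.
\end{corollary}
\begin{proof}
Passing to cofibres we see that $(e_{\xi'})_\MU$ factors through $(e_\xi)_\MU$. For the second statement
apply the first to the induced map and to its right inverse.
\end{proof}

For example, the corollary applies to the projection of the flag bundle of a complex vector bundle onto
its base, by the projective bundle theorem. So for fixed $r$, every complex vector bundle of rank $r$
over an $n$-dimensional complex splits into line bundles over each member of a cover by $o(n)$ open sets.

For a fibre product the usual estimate of the genus is additive. The compatibility of the sections in
Lemma \ref{lem:sections} gives a much better one.

\begin{proposition}\label{prop:max}
For fibrations $\xi$ and $\xi'$ over $B$ we have
$$\gamma(\xi\times_B\xi')=\max\{\gamma(\xi),\gamma(\xi')\}.$$
\end{proposition}
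\begin{proof}
The projections give one inequality. Let $\lambda$ exceed both rates, and let $K$ be a $d$-dimensional
simplicial complex over $B$. By Lemma \ref{lem:sections}, large joins of $\xi$ and of $\xi'$ have
sections over $K$ which over each $K^{(i)}$ involve only the first $\lambda i+C$ factors, where $C$ does
not depend on $K$. Pull them back along the two components of a cellular approximation $K\to K\times K$
of the diagonal. Both components are homotopic to the identity, so the join coordinates give partitions
of unity $(t_a)$ and $(t'_b)$ on $K$ with the following properties: $\xi$ has a section where $t_a>0$,
$\xi'$ has a section where $t'_b>0$, and $t_at'_b=0$ unless $a+b\le\lambda d+2C$.

For $x\in K$ let $I_a(x)$ be the open interval with end-points $\sum_{i<a}t_i(x)$ and
$\sum_{i\le a}t_i(x)$, and define $I'_b(x)$ similarly. The open sets
$$W_{a,b}=\{x\in K\mid I_a(x)\cap I'_b(x)\ne\emptyset\}$$
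cover $K$, and $\xi\times_B\xi'$ has a section over each of them. If $a<a'$ and $b>b'$, then $W_{a,b}$
and $W_{a',b'}$ are disjoint. Grouping the sets by the value of $a+b$ shows that the genus over $K$ is at
most $\lambda d+2C$.
\end{proof}

%======================================================================
\section{Applications}
%======================================================================

In the first two parts of this section $G$ is a finite group and $B=BG$. For a $G$-space $F$ we write
$\g_n(G,F)$ and $\gamma(G,F)$ for the invariants of $EG\times_GF\to BG$. All classes are now
$\MU$-classes, and $f|_H$ denotes the restriction of a class $f$ to $BH$. We first bound the genus from
above by showing that Euler classes have large order, and then construct an obstruction which shows that
the bound is sharp.

%----------------------------------------------------------------------
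\subsection{Genus of finite coverings}\ \\
%----------------------------------------------------------------------

We begin with the reduction to abelian subgroups.

\begin{lemma}\label{lem:transfer}
Let $Z$ be a finite $G$-complex and let $t$ be a class that factors through a shift of $\MU\wedge Z_+$.
Let $f$ be a class with connective target, and assume that $\rho(f|_H)>\mu\ge0$ for every isotropy group
$H$ of $Z$. Then there is a constant $C$ such that $\ord(tf^M)\ge\mu M-C$ for all $M$.
\end{lemma}
\begin{proof}
Let $R$ be the product of the function spectra $\MU^{G/H}$ over the isotropy groups $H$, and let $J$ be
the fibre of $\MU\to R$. The map $J\wedge N\to N$ is null for every $R$-module $N$. The skeletal
filtration of $N=\MU\wedge Z_+$ has $s=\dim Z+1$ layers, which are $R$-modules, so
$J^{\wedge s}\wedge N\to N$ is null. Therefore $t$ factors through $\MU/J^{\wedge s}$.

The order of $f^k$ after smashing its target with $R$ is $\min_H\ord(f^k|_H)$, which is at least $\mu k$
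for some $k$. Lemma \ref{lem:descent}, applied to $f^k$, gives the claim when $k$ divides $M$. The
general case follows because $\ord(tf^M)$ is non-decreasing in $M$.
\end{proof}

\begin{proposition}\label{prop:abelian}
For every $G$-space $F$, the rate $\gamma(G,F)$ is the maximum of the rates $\gamma(A,F)$ over the
abelian subgroups $A\le G$ of prime power order.
\end{proposition}
\begin{proof}
Let $f$ be the Euler class. Restriction does not decrease its asymptotic order. Let $Z$ be the flag
manifold of a faithful unitary representation of $G$. Its isotropy groups are abelian, and the identity
of $\MU$ factors through $\MU\wedge Z_+$ by the projective bundle theorem. Lemma \ref{lem:transfer} with
$t=1$ shows that $\rho(f)$ is the minimum of $\rho(f|_A)$ over the abelian subgroups $A$.

Finally, suppose that a class over a skeleton of $BA$ vanishes on the coverings associated with the Sylow
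subgroups of $A$. Then it is annihilated by the transfers of $1$ from these coverings. Each transfer is
the index of the Sylow subgroup plus a nilpotent element, so the transfers generate the unit ideal and the
class is zero.
\end{proof}

Let now $A$ be an abelian $p$-group of exponent $p^l>1$, and let $\hat A$ be its group of characters,
written additively. The \emph{height} $\hgt(\chi)$ of $\chi\in\hat A$ is the largest $j$ with
$\chi\in p^j\hat A$, and $\hgt(0)=\infty$. Put
$$a_j=1+\Big(1-\frac1{|A[p]|}\Big)\sum_{i=1}^{j}|A[p^i]|,\qquad w_A(\chi)=a_{\hgt(\chi)}
\quad(\chi\ne0).$$
The sequence $a_j$ is increasing, $a_0=1$, and $a_j=c(A[p^{j+1}])$ for $j<l$. The number of elements of
$\hat A[p]$ of height at least $i$ is $|A[p^{i+1}]|/|A[p^i]|$, and therefore
\begin{equation}\label{eq:recursion}
\sum_{\theta\in\hat A[p]}a_{\min\{j,\hgt(\theta)\}}
=|A[p]|+\sum_{i=1}^j\frac{|A[p^{i+1}]|}{|A[p^i]|}(a_i-a_{i-1})=a_{j+1}.
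\end{equation}

Let $x_\chi\in\MU^2(BA)$ be the Euler class of $\chi$. Let $\Theta=\hat A[p]-\{0\}$ and
$z=\prod_{\theta\in\Theta}x_\theta$. We call an element of $\MU^*(BA)$ \emph{$z$-torsion} if it is
annihilated by a power of $z$. Such elements form an ideal.

\begin{lemma}\label{lem:euler}
If $\chi\in p^j\hat A$, then $x_\chi$ is the sum of a class of order at least $2a_j$ and a $z$-torsion
class.
\end{lemma}
\begin{proof}
Enumerate $\hat A[p]$ as $\theta_1,\ldots,\theta_q$, and let $[p](X)$ be the $p$-series of the formal
group law of $\MU$. In $\MU^*[[X,X_1,\ldots,X_q]]$ we have Newton's interpolation formula
$$[p](X)=\sum_{i=0}^{q-1}b_i\prod_{m\le i}(X-X_m)+h\prod_{m\le q}(X-X_m),$$
where the $b_i$ do not involve $X$. Substitute $x_{\theta_m}$ for $X_m$. These are roots of $[p](X)$,
and the difference of any two of them is a unit times some $x_\theta$ with $\theta\in\Theta$, so it
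divides $z$. Setting $X=x_{\theta_1},\ldots,x_{\theta_q}$ in turn we find that all $b_i$ become
$z$-torsion. Hence, modulo $z$-torsion, $x_{p\chi}=[p](x_\chi)$ is a multiple of
$\prod_{\theta\in\hat A[p]}(x_\chi-x_\theta)$.

The lemma holds for $j=0$ because the target $\Sigma^2\MU$ of $x_\chi$ is 2-connective. Assume it up to
$j$, and let $\chi\in p^j\hat A$. Modulo $z$-torsion, $x_\chi-x_\theta$ has order at least
$2a_{\min\{j,\hgt(\theta)\}}$. The claim for $p\chi$ follows from \eqref{eq:recursion}.
\end{proof}

\begin{lemma}\label{lem:gluing}
Let $f$ be a class over $BA$ with connective target that factors through the product
$x_{\chi_1}\cdots x_{\chi_d}$, where all $\chi_i\ne0$. Then $\rho(f)$ is at least the minimum of
$2\sum_iw_A(\chi_i)$ and of the numbers $\rho(f|_H)$ for proper subgroups $H<A$.
\end{lemma}
\begin{proof}
Let $\mu\ge0$ be smaller than this minimum. By Lemma \ref{lem:euler} we can write $f=y+t$, where
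$\ord(y)\ge\mu$ and $t$ factors through an element of $\MU^*(BA)$ annihilated by some $z^N$. The class
$z^N$ is the Euler class of a representation $W$ with $W^A=0$. By the Gysin sequence $t$ factors through
a shift of $\MU\wedge S(W)_+$, and the unit sphere $S(W)$ has only proper isotropy groups. Now
$$f^M=y^M+\sum_{i=0}^{M-1}y^i\,t\,f^{M-1-i},$$
so Lemmas \ref{lem:order} and \ref{lem:transfer} give $\ord(f^M)\ge\mu(M-1)-C$. Thus $\rho(f)\ge\mu$.
\end{proof}

\begin{proposition}\label{prop:upper}
If $F$ is a finite $A$-set, then $\gamma(A,F)\le1/c(A,F)$.
\end{proposition}
\begin{proof}
We use induction on $|A|$. If $F$ has a fixed point, as it does for the trivial group, then the rate is
zero. Otherwise let $j<l$ be the largest integer for which $A[p^j]$ has a fixed point in $F$. Then
$$c(A,F)\le c(A[p^{j+1}])=a_j.$$
For each non-zero $\psi\in p^j\hat A$ put $F_\psi=F\sqcup A/\ker\psi$. The kernels of these characters
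intersect in $A[p^j]$. Hence every isotropy group of $\prod_\psi F_\psi$ has a fixed point in $F$, and
there is an equivariant map $\prod_\psi F_\psi\to F$. By Proposition \ref{prop:max},
$$\gamma(A,F)\le\max_\psi\gamma(A,F_\psi).$$

Fix $\psi$ and let $f$ be the square of the Euler class of $F_\psi$. The unit circle of $\psi$ is a free
one-dimensional $A/\ker\psi$-complex, so it maps equivariantly to the connected space
$(A/\ker\psi)^{*2}\subset F_\psi^{*2}$. Therefore $f$ factors through $x_\psi$, and
$w_A(\psi)\ge a_j\ge c(A,F)$. For a proper subgroup $H$ the induction hypothesis gives
$\gamma(H,F_\psi)\le\gamma(H,F)\le1/c(A,F)$, that is, $\rho(f|_H)\ge2c(A,F)$. By Lemma \ref{lem:gluing}
we have $\rho(f)\ge2c(A,F)$, so $\gamma(A,F_\psi)\le1/c(A,F)$ by Theorem \ref{thm:growth}.
\end{proof}

We turn to the lower bound. Write $A=\ZZ/p^{l_1}\times\cdots\times\ZZ/p^{l_r}$ with all $l_i\ge1$, and
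embed $A$ in the torus $\TT=(S^1)^r$. Let $\EE$ be Morava $E$-theory of height $r$ with residue field
$\bar\FF_p$. It is an even periodic $E_\infty$-ring \cite{GH} with
$\EE_0=W(\bar\FF_p)[[u_1,\ldots,u_{r-1}]]$. Put $\Gamma=\EE^{B\TT}$, so that
$\pi_0\Gamma=\EE_0[[x_1,\ldots,x_r]]$. From now on Euler classes and the series $[p](X)$ are taken in
$\EE$-theory, in degree zero.

\begin{lemma}\label{lem:valuation}
There is a surjection of $\pi_0\Gamma$ onto a discrete valuation ring $\OO$ with uniformizer $x_1$ that
sends every $[p^{l_i}](x_i)$ to zero, and such that for every non-zero $\chi\in\hat A$ the image of
$x_\chi$ has valuation $w_A(\chi)$.
\end{lemma}

Here $x_\chi$ is the Euler class of any extension of $\chi$ to $\TT$. Its image does not depend on the
extension.

\begin{proof}
The first step is Drinfeld's argument for the regularity of rings of level structures. The $p^l$-torsion
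points of the formal group over an algebraic closure of the fraction field of $\EE_0$ form a group
isomorphic to $(\ZZ/p^l)^r$. Choose an embedding $\chi\mapsto x_\chi$ of $\hat A$ into this group, and
let $D$ be the $\EE_0$-algebra generated by the $x_\chi$. It is a quotient of $\pi_0\Gamma$ and a domain
that is finite over $\EE_0\subset D$, so it is local of dimension $r$. The $p^r$ elements $x_\theta$ with
$\theta\in\hat A[p]$ are all the roots of the Weierstrass polynomial of $[p](X)$. Hence in $D[[X]]$
\begin{equation}\label{eq:level}
[p](X)=(\text{unit})\cdot\prod_{\theta\in\hat A[p]}(X-x_\theta).
\end{equation}
Modulo $(x_1,\ldots,x_r)$ this is a unit times $X^{p^r}$, so $p,u_1,\ldots,u_{r-1}$ lie in that ideal.
Thus $x_1,\ldots,x_r$ generate the maximal ideal, and $D$ is regular.

Choose $\lambda_1=1,\lambda_2,\ldots,\lambda_r\in W(\bar\FF_p)$ whose residues are linearly independent
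over $\FF_p$, and put $\OO=D/(x_i-\lambda_ix_1\mid i\ge2)$. This is a discrete valuation ring with
uniformizer $x_1$. Denote its valuation by $v$. If $\chi$ has coordinates $n_1,\ldots,n_r$, then
$x_\chi\equiv(\sum n_i\lambda_i)x_1$ modulo $x_1^2$. So $v(x_\chi)=1=a_0$ when $\chi$ has height 0.

A character of height $j+1$ has the form $p\chi$ with $\hgt(\chi)=j$. For $\theta\in\hat A[p]$ we have
$p(\chi-\theta)=p\chi$, so $\hgt(\chi-\theta)\le j$, and it follows that
$\hgt(\chi-\theta)=\min\{j,\hgt(\theta)\}$. Since $x_\chi-x_\theta$ is a unit times $x_{\chi-\theta}$,
induction together with \eqref{eq:level} and \eqref{eq:recursion} gives $v(x_{p\chi})=a_{j+1}$.
\end{proof}

The kernel of $\pi_0\Gamma\to\OO$ is generated by a regular sequence $(y_i)$, because both rings are
regular. Let $\KK$ be the smash product over $\Gamma$ of the cofibres $\Gamma/y_i$. Its homotopy is $\OO$
in even degrees and zero in odd degrees. Since $\pi_1(\Gamma/y_i)=0$, multiplication by $y_i$ is null on
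$\Gamma/y_i$. Hence every element of the kernel acts on $\KK$ by a null map. For a space $Z$ over $B\TT$
define $h(Z)\in\{0,1,\ldots,\infty\}$ by
$$\ker\big(\OO\to\pi_0(\KK\wedge_\Gamma\EE^Z)\big)=x_1^{h(Z)}\OO.$$
If there is a map $Z\to Z'$ over $B\TT$, then $h(Z)\le h(Z')$.

We will estimate $h$ for spaces that depend on an integer $m\ge1$. Let us call a sequence of
$\pi_0\Gamma$-modules indexed by $m$ \emph{negligible} if it is annihilated by a power of $x_1$ that does
not depend on $m$.

\begin{lemma}\label{lem:tor}
Let $\TT\to\TT'=(S^1)^q$ be a homomorphism whose components restrict to non-zero characters
$\chi_1,\ldots,\chi_q$ of $A$, and put $\Gamma'=\EE^{B\TT'}$. For a non-empty set
$\sigma\subset\{1,\ldots,q\}$ let $P_{\sigma,m}\subset B\TT'$ be the preimage of the $(2m-2)$-skeleton of
$(\CC P^\infty)^\sigma$, and put
$$\KK_{\sigma,m}=\KK\wedge_{\Gamma'}\EE^{P_{\sigma,m}},\qquad v_\sigma=\min_{i\in\sigma}w_A(\chi_i).$$
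Then the unit induces a map $\pi_*\KK/(x_1^{mv_\sigma})\to\pi_*\KK_{\sigma,m}$ with negligible kernel and
cokernel.
\end{lemma}
\begin{proof}
Let $I$ be the ideal generated by the variables in $\Pi=\ZZ[X_i\mid i\in\sigma]$, and send $X_i$ to the
Euler class of the $i$-th coordinate. These classes form a regular sequence in $\pi_*\Gamma'$, and
$\EE^*(P_{\sigma,m})=\pi_*\Gamma'/I^m$. So the K\"unneth spectral sequence \cite[IV.4]{EKMM} has the form
$$\Tor^\Pi_*(\pi_*\KK,\Pi/I^m)\Longrightarrow\pi_*\KK_{\sigma,m}.$$
It has at most $q+1$ non-zero columns, and its zeroth column is $\pi_*\KK/(x_1^{mv_\sigma})$. It is
enough to show that the other columns are annihilated by $x_1^{v_\sigma}$.

The ideal $I^m$ has a finite graded free resolution whose differentials are matrices of linear forms,
namely an Eagon--Northcott complex \cite{EN}. Let $X_{i_0}$ be a variable whose image $x\in\OO$ has
valuation $v_\sigma$. Inverting $X_{i_0}$ and taking degree zero turns the augmented resolution into a
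split exact complex over $\ZZ[X_i/X_{i_0}]$. This ring maps to $\OO$, so we obtain a split exact complex
of free $\OO$-modules. The complex that computes $\Tor^\Pi_*(\OO,\Pi/I^m)$ arises from it by multiplying
the augmentation by $x^m$ and all other differentials by $x$. Its homology in positive degrees is
therefore annihilated by $x$.
\end{proof}

\begin{lemma}\label{lem:skeleton}
There is a constant $C$ such that $h(BA^{(n)})\ge n/2-C$ for all $n$.
\end{lemma}
\begin{proof}
Let $P_m$ be the $(2m-2)$-skeleton of $B\TT$ and let $Z_m$ be its preimage under the bundle $BA\to B\TT$
with fibre $\TT/A$. This bundle is the fibre product of the circle bundles with Euler classes
$[p^{l_i}](x_i)$. So $\EE^{Z_m}$ is obtained from $\EE^{P_m}$ by taking successive cofibres of
multiplication by these classes. They act on $\KK$ by null maps, and hence
$\KK\wedge_\Gamma\EE^{P_m}\to\KK\wedge_\Gamma\EE^{Z_m}$ is split injective. Lemma \ref{lem:tor} with
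$\TT'=\TT$ and $\sigma=\{1,\ldots,r\}$ gives $h(Z_m)=h(P_m)\ge m-O(1)$. Finally, $Z_m\to BA$ deforms into
$BA^{(n)}$ when $2m-2+r\le n$.
\end{proof}

\begin{lemma}\label{lem:fixedpointfree}
There is a constant $C$ such that $h(EA\times_AY)\le c(A)\,m+C$ for every $A$-complex $Y$ with
$Y^A=\emptyset$ and $\dim Y<2m$.
\end{lemma}
\begin{proof}
Extend the characters in $\Theta$ to $\TT$, to obtain a homomorphism $\TT\to\TT'=(S^1)^\Theta$. For a
non-empty $\sigma\subset\Theta$ let $Y_{\sigma,m}\subset(S^\infty)^\sigma$ be the preimage of the
$(2m-2)$-skeleton of $(\CC P^\infty)^\sigma$. This is a $(2m-2)$-connected $\TT'$-space whose Borel
construction is equivalent to $P_{\sigma,m}$. Let $Y_m$ be the homotopy colimit of the spaces
$Y_{\sigma,m}$ along the coordinate projections.

If $H<A$ is a proper subgroup, then the set $\Theta_H$ of characters in $\Theta$ that vanish on $H$ is
non-empty. The fixed set $Y_m^H$ is the homotopy colimit of the $Y_{\sigma,m}$ over the contractible poset
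of non-empty subsets of $\Theta_H$, so it is $(2m-2)$-connected. By equivariant obstruction theory there is
an $A$-map $Y\to Y_m$. Consequently the map $\KK\to\KK\wedge_\Gamma\EE^{EA\times_AY}$ factors through
$$\KK\wedge_{\Gamma'}\EE^{E\TT'\times_{\TT'}Y_m}\simeq
\operatorname*{holim}_{\emptyset\ne\sigma\subset\Theta}\KK_{\sigma,m}=:\mathcal L_m.$$

Choose $\theta\in\Theta$ of height $l-1$. Then $w_A(\theta)=c(A)$ is the largest value of $w_A$. The fibre
of the projection $\mathcal L_m\to\KK_{\{\theta\},m}$ is the homotopy limit, over the non-empty
$\sigma\subset\Theta-\{\theta\}$, of the fibres of the maps
$$\KK_{\sigma,m}\longrightarrow\KK_{\sigma\cup\{\theta\},m}.$$
Since $v_\sigma=v_{\sigma\cup\{\theta\}}$, Lemma \ref{lem:tor} shows that these fibres have negligible
homotopy groups. The same is then true of their limit over a fixed finite poset. The element
$x_1^{c(A)m}\in\OO$ maps to zero in $\pi_0\KK_{\{\theta\},m}$. Hence $x_1^{c(A)m+C}$ maps to zero in
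$\pi_0\mathcal L_m$, for some $C$ independent of $m$.
\end{proof}

We now have all the ingredients for our main result.

\begin{theorem}\label{thm:coverings}
Let a finite group $G$ act on a non-empty finite set $F$. Let $c(G,F)$ be the minimum of the numbers
$c(A)$ defined in \eqref{eq:c} over the abelian subgroups $A\le G$ of prime power order with
$F^A=\emptyset$, or $\infty$ if there are none. Then
$$\frac{n+1}{c(G,F)}\le\g_n(G,F)\le\frac n{c(G,F)}+o(n).$$
\end{theorem}
\begin{proof}
By Theorem \ref{thm:growth} it suffices to show that $\gamma(G,F)=1/c(G,F)$. Propositions
\ref{prop:abelian} and \ref{prop:upper} give $\gamma(G,F)\le1/c(G,F)$. Conversely, let $A$ be an abelian
$p$-subgroup with $F^A=\emptyset$, and put $m=\lceil\g_n(A,F)/2\rceil$. By Schwarz's theorem there is a
map $BA^{(n)}\to EA\times_AF^{*2m}$ over $BA$. The join $F^{*2m}$ has dimension $2m-1$ and no fixed points,
so Lemmas \ref{lem:skeleton} and \ref{lem:fixedpointfree} give $n/2\le c(A)\,m+O(1)$. Therefore
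$\gamma(G,F)\ge\gamma(A,F)\ge1/c(A)$.
\end{proof}

In particular, the growth rate $\gamma(G,F)$ is always zero or the reciprocal of an integer. Every value
$c(A)$ occurs: take for $F$ the disjoint union of the orbits $A/H$ with $H$ maximal. For this $F$, an
$A$-complex of dimension less than $k$ maps to $F^{*k}$ if and only if it has no fixed points. We obtain the
following sharp theorem of Borsuk--Ulam type.

\begin{corollary}
Let $A$ be a non-trivial abelian $p$-group. The least dimension of an $A$-complex without fixed points that
receives an equivariant map from every free $A$-complex of dimension $n$ is $n/c(A)+o(n)$.
\end{corollary}

For connected coverings the rate is never zero. Indeed, Fein, Kantor and Schacher \cite{FKS} proved, using
the classification of finite simple groups, that a finite group acting transitively on at least two points
contains an element of prime power order without fixed points.

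\begin{corollary}
If $H$ is a proper subgroup of a finite group $G$, then the genus of the covering $BH\to BG$ over the
$n$-skeleton is asymptotic to $n/c$ for the positive integer $c=c(G,G/H)$.
\end{corollary}

%----------------------------------------------------------------------
\subsection{Genus of bundles with finite structure group}\ \\
%----------------------------------------------------------------------

Let $V\ne0$ be an orthogonal representation of $G$. Then $\g_n(G,S(V))$ is the least $k$ such that every
vector bundle with structure group $G$ and fibre $V$ over an $n$-dimensional complex has $k$ sections
without a common zero. Put
$$c(G,V)=\min_A\sum_\chi w_A(\chi).$$
Here $A$ runs over the abelian subgroups of prime power order with $V^A=0$, and $\chi$ runs over the
characters of $A$ in $V\otimes\CC$, counted with multiplicity. An empty minimum is again $\infty$. For
cyclic $p$-groups the following formula is due to Crabb \cite{Crabb}, with a bounded error.

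\begin{theorem}
We have $\g_n(G,S(V))=n/c(G,V)+o(n)$.
\end{theorem}
\begin{proof}
Let $f$ be the square of the Euler class of $S(V)$, and let $A$ be an abelian $p$-subgroup. Under the Thom
isomorphism $f|_A$ is the product of the $\MU$-classes $x_\chi$, and it is zero if $V^A\ne0$.
Lemma \ref{lem:gluing} and induction on $|A|$ give $\rho(f|_A)\ge2c(G,V)$. So
$\gamma(G,S(V))\le1/c(G,V)$ by Proposition \ref{prop:abelian}.

Conversely, let $V^A=0$ and $\g_n(A,S(V))\le2m$. Then the $m$-th power of the $\EE$-theory Euler class of
$V\otimes\CC$ vanishes on $BA^{(n)}$. By Lemma \ref{lem:valuation} this gives
$h(BA^{(n)})\le m\sum_\chi w_A(\chi)$, and Lemma \ref{lem:skeleton} yields the opposite inequality.
\end{proof}

For an arbitrary finite complex as fibre we can still decide whether the growth is linear.

\begin{corollary}
Let $F$ be a finite $G$-complex. Then $\g_n(G,F)=o(n)$ if and only if every abelian subgroup of $G$ of prime
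power order has a fixed point in $F$.
\end{corollary}
\begin{proof}
Let $F_0$ be the disjoint union of one orbit of each type that occurs in $F$, and let $d=\dim F$. The same
subgroups have fixed points in $F$ and in $F_0$, and there are $G$-maps $F_0\to F\to F_0^{*(d+1)}$. Hence
$\g_n(G,F)\le\g_n(G,F_0)\le(d+1)\g_n(G,F)$, and Theorem \ref{thm:coverings} applies.
\end{proof}

%----------------------------------------------------------------------
\subsection{Category and topological complexity}\ \\
%----------------------------------------------------------------------

Let $X$ be a connected non-contractible CW-complex, and let $\pi_X$ be its based path fibration. For large
$n$ we have $\g_n(\pi_X)\ge2$. Since $\Omega X^{(n)}\to\Omega X$ is an $(n-1)$-equivalence, the comparison
theorem of \cite{Pav} then gives $\cat(X^{(n)})=\g_n(\pi_X)$. Recall also that the topological complexity of
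$X$ is the genus of the end-point fibration $\varepsilon_X\colon X^I\to X\times X$.

\begin{theorem}
Let $X$ and $Y$ be connected non-contractible CW-complexes.
\begin{itemize}
\item[(1)] The limit $\kappa(X)=\lim_n\cat(X^{(n)})/n$ is the reciprocal of the asymptotic order of the
Euler class of $\pi_X$ in complex cobordism.
\item[(2)] $\kappa(X\times Y)=\max\{\kappa(X),\kappa(Y)\}$.
\item[(3)] $\gamma(\varepsilon_X)=\kappa(X)$.
\end{itemize}
\end{theorem}
\begin{proof}
Statement (1) is Theorem \ref{thm:growth}. The fibration $\pi_{X\times Y}$ is the fibre product of the
pullbacks of $\pi_X$ and $\pi_Y$ along the projections. These pullbacks have rates $\kappa(X)$ and
$\kappa(Y)$, because the projections have sections, so (2) follows from Proposition \ref{prop:max}. Finally,
$\pi_X$ is a pullback of $\varepsilon_X$, and $\pi_{X\times X}$ maps fibrewise to $\varepsilon_X$. Thus
$\kappa(X)\le\gamma(\varepsilon_X)\le\kappa(X\times X)$, and (3) follows from (2).
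\end{proof}

By (3), planning motions in $X$ for $n$-dimensional families of initial and final positions requires, up to
$o(n)$, no more rules than planning motions to a single fixed position.

\end{document}
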